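\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sk}{\mathfrak{s}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\rR}{\mathrm{R}}
\newcommand{\step}[1]{\smallskip\noindent\textsc{Step}~#1.}

\begin{document}
\title{Ballistic Phase of Random Walks\\ with General Self-Interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
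Ioffe and Velenik described the ballistic phase of self-interacting random
walks whose potential is purely attractive or purely repulsive, or close to
such a potential. We remove this hypothesis in all dimensions $d\ge2$. The
energy may be any non-decreasing function of site and bond local times, hard
cores included, plus a bounded finite-range term of any sign and strength. We
prove that the free energy exists. The walk is ballistic, with sharp local
limit asymptotics, at every drift outside a compact convex set. It is
sub-ballistic in the interior of this set and at zero drift. The results cover
the self-avoiding walk with nearest-neighbour attraction at all temperatures.
The proof replaces sub- and super-multiplicativity by a sewing construction,
whose cost is controlled by the travelling salesman theorem of Jones and
Okikiolu.
\end{abstract}

\section{Introduction and results}

A polymer in a poor solvent cannot overlap itself, and yet it gains energy by
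touching itself. The partition functions of such models are in general neither
sub- nor super-multiplicative, and this blocks most of the usual arguments.

When the interaction has a definite sign, the effect of a drift (a pulling
force) is well understood. Building on the Ornstein--Zernike theory of
\cite{CC,CIV}, Ioffe and Velenik \cite{IV08} identified the ballistic phase of
repulsive and of attractive walks and proved local limit theorems in it; see
also \cite{IV10}. They allowed small perturbations of these two cases as well.
Critical drifts of attractive walks were treated in \cite{IV12,KM}. At zero
drift, sub-ballisticity was proved by Duminil-Copin and Hammond \cite{DH} for
the self-avoiding walk (see \cite{APPP} for a quantitative version), and by
Smirnova \cite{Sm} for self-repelling polymers.

Much less is known when excluded volume competes with attraction. The
introduction of \cite{IV12} singles out the pulled self-avoiding walk with
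attracting contacts as inaccessible to the available methods. Even its free
energy at zero force is problematic. Tesi, Janse van Rensburg, Orlandini and
Whittington \cite{TJOW} proved that the limit exists for polygons, and for walks
when contacts are repulsive. Ueltschi \cite{U} and Hammond and Helmuth \cite{HH}
proved existence for walks with certain \emph{weak} attractions. We know of no
such result for strong attraction.

In this paper we show that no assumption on the sign or the strength of the
interaction is needed:
\begin{itemize}
\item The free energy exists at every drift. At zero drift it equals the free
energy of closed paths.
\item Whenever the drift raises the free energy, the walk is ballistic, it
splits into irreducible pieces with exponential tails, and its end-point obeys a
local limit theorem.
\item In the interior of the set of remaining drifts, and always at zero drift,
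the walk is sub-ballistic.
\end{itemize}

The general plan (skeletons, irreducible decomposition, local limit theory) is
that of \cite{IV08}, and irreducible bridges go back to Kesten \cite{K}. The new
element is the estimate on the weight of a skeleton. We cut the path in space
rather than in time, and sew all the strands found in a box into one path.
Interactions inside a box are thus retained and never have to be estimated. The
sewing is cheap because, on a suitable scale, a curve either visits few boxes or
is nearly straight in most of them. At zero drift we follow the two-step
strategy of \cite{DH}.

\subsection{Class of models}
Let $d\ge2$. A nearest-neighbour path $\gamma=(\gamma(0),\dots,\gamma(n))$ in
$\Z^d$ has length $|\gamma|=n$ and displacement $D(\gamma)=\gamma(n)-\gamma(0)$.
Let $l_x$ be its number of visits to the site $x$, and $l_b$ its number of
crossings of the unoriented bond $b$. Its energy is
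\begin{equation}\label{eq:Phi}
\Phi(\gamma)=\Phi(l)=\sum_x\phi(l_x)+\sum_b\chi(l_b)+\sum_{x:\,l_x>0}\psi(\theta_xl),
\end{equation}
where $\theta_xl$ is the field $l$ seen from $x$. We make two assumptions.

\smallskip\noindent{\bf (N)} The functions $\phi,\chi:\{0,1,\dots\}\to[0,\infty]$
are non-decreasing, vanish at $0$ and are finite at $1$.

\smallskip\noindent{\bf (B)} The function $\psi$ is real-valued, bounded and
invariant under the lattice symmetries fixing $0$. For some integer $\rho\ge1$,
it depends only on the local times of the sites and bonds in $[-\rho,\rho]^d$.

\smallskip\noindent
Put $w(\gamma)=e^{-\Phi(\gamma)}$. For $h\in\R^d$ define, on paths of length $n$
started at $0$,
\[
\PP_n^h(\gamma)=\frac{w(\gamma)e^{(h,D(\gamma))}}{Z_n^h},\qquad
Z_n^h=\sum_{|\gamma|=n}w(\gamma)e^{(h,D(\gamma))},\qquad Z_n=Z_n^0 .
\]
A \emph{closed path} has $\gamma(n)=\gamma(0)$, and its local times count these
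two times as one visit. We write $Z_n^\circ$ for the total weight of closed
paths of length $n$ rooted at $0$.

\subsection{Some examples}
\begin{enumerate}
\item The site and unoriented bond potentials of \cite{IV08} have $\psi=0$.
There the potential must also be super-additive (repulsive) or sub-additive
(attractive). Here it need be neither. For instance, one may charge $\beta$ per
visited site and allow at most ten visits to each site.
\item The interacting self-avoiding walk has $\phi(l)=\infty$ for $l\ge2$ and
$\psi=-\frac\beta2\#\{y\sim0:\ l_y>0,\ l_{\{0,y\}}=0\}$, with any $\beta\in\R$.
\item Rewards for adjacent parallel bonds (the nearest-neighbour case of
\cite{HH}) and bending energies of self-avoiding walks also satisfy {\bf (B)}.
\end{enumerate}

\subsection{Free energy and the critical shape}
Since convergence is part of what we have to prove, we set
\[
\Lambda(h)=\limsup_{n\to\infty}\frac1n\log Z_n^h,\qquad \lambda_0=\Lambda(0),\qquad
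\K=\{h:\Lambda(h)=\lambda_0\}.
\]
The function $\Lambda$ is finite, convex and invariant under lattice symmetries.
By symmetry $Z_n^h\ge Z_n$, and straight paths give
$\Lambda(h)\ge\|h\|_\infty-C$. Hence $\K$ is compact and convex, and it either
equals $\{0\}$ or contains $0$ in its interior. For the models of \cite{IV08} it
is the limiting Wulff shape $\K_{\lambda_0}$. Finally, let
\[
J_h(u)=\sup_{g\in\R^d}\{(g-h,u)-\Lambda(g)+\Lambda(h)\}.
\]

\subsection{Main result}
\begin{theorem}\label{thm:main}
Let $d\ge2$ and assume {\bf (N)} and {\bf (B)}.

\smallskip\noindent
{\rm 1)} For every $h$ one has $\frac1n\log Z_n^h\to\Lambda(h)$, and $D/n$
satisfies under $\PP_n^h$ a large deviation principle with rate function $J_h$.
Moreover $\frac1{2n}\log Z^\circ_{2n}\to\lambda_0$.

\smallskip\noindent
{\rm 2)} On $\R^d\setminus\K$ the function $\Lambda$ is real analytic with
positive definite Hessian, and $\nabla\Lambda$ is a diffeomorphism onto an open
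set $\cV\subset\R^d\setminus\{0\}$. Let $h\notin\K$ and
$\bar v_h=\nabla\Lambda(h)$. For every $\epsilon>0$ there is $\kappa>0$ such that,
for large $n$,
\begin{equation}\label{eq:ball}
\PP_n^h\bigl(\|D/n-\bar v_h\|\ge\epsilon\bigr)\le e^{-\kappa n}.
\end{equation}
There is a positive real analytic function $B$ on $\R^d\setminus\K$ such that
$Z_n^h=B(h)e^{n\Lambda(h)}(1+o(1))$ and
\begin{equation}\label{eq:llt}
\PP_n^h(D=x)=\frac{2B(g)}{B(h)\sqrt{(2\pi n)^d\det\nabla^2\Lambda(g)}}\,
e^{-nJ_h(x/n)}\,(1+o(1)),
\end{equation}
where $\nabla\Lambda(g)=x/n$. This holds uniformly over $x\in\Z^d$ with
$\|x\|_1\equiv n\pmod2$ and $x/n$ in a compact subset of $\cV$.

\smallskip\noindent
{\rm 3)} If $h\in\operatorname{int}\K$ or $h=0$, then \eqref{eq:ball} holds with
$\bar v_h=0$. In the first case
$J_h(u)\ge\operatorname{dist}(h,\partial\K)\,\|u\|$.
\end{theorem}

\begin{remark}
Non-zero drifts $h\in\partial\K$ are covered by part 1) only. Their behaviour is
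expected to depend on the model and on the dimension, see the discussion in
\cite{IV12}. We do not decide for which interactions $\K\ne\{0\}$. Potentials
depending on oriented bonds, and the case $d=1$, are not treated.
\end{remark}

Throughout, $r=\rho+1$, $\|\cdot\|$ is the Euclidean norm and $\se_1,\dots,\se_d$
are the unit vectors. Constants $c,C>0$ may change from line to line. They
depend only on $d$ and $\Phi$ unless we say otherwise. Paths of infinite energy
are ignored.

\section{Coarse graining}
Formula \eqref{eq:Phi} makes sense for any finitely supported field $l$. We use
it through two immediate consequences of {\bf (N)} and {\bf (B)}.

\smallskip\noindent{\bf (E1)} Suppose that $l'$ differs from $l$ on at most $j$
sites and bonds. Suppose that on each of these either $l'\le l$, or $l'\le2$ and
the corresponding value of $\phi$ or $\chi$ is finite. Then
$\Phi(l')\le\Phi(l)+Cj$.

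\smallskip\noindent{\bf (E2)} Cut $\Z^d$ into regions $Q$ along some hyperplanes
$\{x_i=t+\frac12\}$, $t\in\Z$. Let $l^Q$ be the restriction of $l$ to the sites
and bonds contained in $Q$. Then $\sum_Q\Phi(l^Q)\le\Phi(l)+Cj$, where $j$ is
the number of occupied sites within distance $r$ of the cuts.

\smallskip\noindent
Note also that a path which crosses a bond twice visits some site twice. If such
a path has finite energy, then $\phi(2)$ and $\chi(2)$ are both finite.

\subsection{Sewing strands}
Let $Q\subset\Z^d$ be a rectangular box. A \emph{port} is a pair $p=(u_p,\nu_p)$
with $u_p\in Q$, $\nu_p\in\{\pm\se_i\}$ and $u_p+\nu_p\notin Q$. Declare
$(u,\nu)$ adjacent to $(u',\nu)$ if $u\sim u'$, and to $(u,\nu')$ if
$\nu\perp\nu'$. The resulting graph $\Sigma$ is connected and has degree $2d-2$.
If $Q$ is a cube, the distance between $p$ and $p'$ in $\Sigma$ is at most
$C(\|u_p-u_{p'}\|+1)$.

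Set $q=4d-4$ and $M=3q+1$. We draw the product graph $\Sigma\times\{0,\dots,M\}$,
without its horizontal edges of height $0$, in the lattice. The vertex $(p,j)$ is
placed at $u_p+j\nu_p$. Edges become bonds, with one exception: the edge between
$(u,\nu)$ and $(u,\nu')$ at height $j$ becomes the L-shaped path through
$u+j\nu+j\nu'$. Outside $Q$ this drawing has no self-intersections.

The \emph{strands} of $\gamma$ in $Q$ are its maximal sub-paths inside $Q$,
listed in order of time. Each strand has two ends. An end is \emph{attached} to
the port through which $\gamma$ enters or leaves, or else it is \emph{loose},
meaning that it is an end of $\gamma$. The list of the positions and attachments
of the ends is the \emph{pattern}. Let $k_p$ be the number of ends attached to
$p$, and call $p$ \emph{used} if $k_p>0$.

Let $\cT$ be a family of disjoint trees in $\Sigma$ covering all used ports, and
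let $|\cT|$ be its total number of vertices. A tree $T$ is \emph{odd} if
$\sum_{p\in T}k_p$ is odd. In each odd tree we choose a used port $p_T$. The
family is \emph{admissible} if
\begin{itemize}
\item the strands link the loose ends and the trees containing used ports into a
single connected graph, and
\item the number of loose ends plus the number of odd trees is $0$ or $2$.
\end{itemize}

\begin{lemma}[Sewing]\label{lem:sew}
If $\cT$ is admissible, the strands can be joined into one path $\sigma$ by
adding at most $C|\cT|$ steps, all in the drawing of
$\bigcup_{T\in\cT}T\times\{0,\dots,M\}$, in such a way that
\[
\Phi(\sigma)\le\Phi(l^Q)+C|\cT| .
\]
The end-points of $\sigma$ are the loose ends and the points $(p_T,M)$ for odd
$T$. If there are none, $\sigma$ is closed. The added steps, and the order and
orientation of the strands in $\sigma$, depend only on the pattern, on $\cT$ and
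on the ports $p_T$.
\end{lemma}

\begin{proof}
Ignore trees without used ports. We build an Eulerian multigraph $H$. To begin
with, $H$ has one edge for each strand, an end attached to $p$ being identified
with $(p,0)$.

\step{1} Fix $T\in\cT$ and let $S$ be its set of used ports. Take a tour of $T$
crossing each edge twice, and cut it at its visits to $S$. Keep the pieces with
distinct end-points and replace them by geodesics of $T$. We obtain a family
$\cP$ of paths which connect $S$ and meet $S$ only at their end-points. Each
vertex lies on at most $2(2d-2)=q$ of them.

Root $T$ and order $\cP$ by increasing depth of the vertex closest to the root.
Every earlier path meeting $\pi\in\cP$ contains that vertex of $\pi$. A greedy
choice therefore gives colours $c(\pi)\in\{1,\dots,q\}$ such that intersecting
paths have different colours.

\step{2} For $p\in S$, add the vertical edges from $(p,0)$ to $(p,2q)$, once if
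$k_p$ is odd and twice if $k_p$ is even. Let $O=\{p\in S:k_p\text{ odd}\}$. Put
$O'=O\triangle\{p_T\}$ if $T$ is odd, and $O'=O$ otherwise. As $|O'|$ is even and
$\cP$ connects $S$, there is $\cP'\subset\cP$ such that $O'$ is the set of ports
at which an odd number of members of $\cP'$ end. Add each $\pi\in\cP'$ to $H$ at
height $2q+c(\pi)$.

Above each $p\in S$, mark the following heights: $2q$ if $p\in O$; $2q+c(\pi)$
for every $\pi\in\cP'$ ending at $p$; and $M$ if $T$ is odd and $p=p_T$. The
marks are distinct and even in number. Join the first to the second, the third
to the fourth, and so on, by vertical segments.

Once this is done for all trees, the only vertices of odd degree are the loose
ends and the points $(p_T,M)$. If there are two of them, join them by a
fictitious edge. Discard the components which contain no strand.

\step{3} Run through the paths $\pi\in\cP$ of all trees. Let $\pi$ have ends
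$p,p'$ and colour $c$. If $(p,0)$ and $(p',0)$ currently lie in different
components, delete one vertical edge between heights $2c-1$ and $2c$ above each
of $p$ and $p'$, and add copies of $\pi$ at these two heights. By the choice of
colours, the deleted edges were still present and the interiors of the copies
were free. A graph with even degrees has no bridge, so the move merges the two
components. All degrees remain even.

At the end, the used ports of each tree lie in one component. By admissibility
$H$ is connected. Fix an Euler circuit of $H$, remove the fictitious edge, and
let $\sigma$ be the corresponding lattice path.

\smallskip
Inside $Q$, local times change only at the sites $u_p$, and they do not increase.
Indeed, passing from a strand to a strand at $(p,0)$ saves one visit. Passing
from a vertical edge to a vertical edge costs one visit, but this happens at
most once at $p$, and then the $k_p\ge2$ ends at $p$ are paired with each other.
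The added sites and bonds have local time $1$, except in the doubled columns,
where it is at most $2$. A column is doubled only if $\gamma$ crosses some bond
twice. Now apply {\bf (E1)}.
\end{proof}

\subsection{Regular boxes}
A \emph{$K$-grid} is a partition of $\Z^d$ into cubes of side $K$ by the
\emph{walls} $\{x_i\in s_i-\frac12+K\Z\}$, where $s\in\{0,\dots,K-1\}^d$. Let $Q$
be a box of the grid visited by $\gamma$. We call $Q$ \emph{$\delta$-regular} if
it contains no loose end and has a strand, the \emph{witness}, such that every
end of every strand in $Q$ is within distance $\delta K$ of one of the two ends
of the witness.

\begin{lemma}\label{lem:regular}
For all $\delta\in(0,\frac12)$ and $K_0$ there is $K_1$ with the following
property. For $n$ large, every path of length $n$ admits a $K$-grid,
$K_0\le K\le K_1$, such that
\begin{enumerate}
\item[(a)] it makes at most $Cn/K$ visits to sites within distance $r$ of the
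walls;
\item[(b)] at most $\delta^dn/K$ of the visited boxes fail to be
$\delta$-regular.
\end{enumerate}
\end{lemma}

We rely on the following theorem of Jones \cite{J} ($d=2$) and Okikiolu \cite{O}
(all $d\ge2$). Let $\Gamma\subset\R^d$ be compact and connected. For a dyadic cube
$P$ meeting $\Gamma$, let $3P$ be the concentric cube three times as large, and
let
$\beta(P)=\inf_\ell\sup_{x\in\Gamma\cap3P}\operatorname{dist}(x,\ell)/\operatorname{diam}(3P)$,
the infimum being over lines. Then
\begin{equation}\label{eq:jones}
\sum_P\beta(P)^2\operatorname{diam}P\le C(d)\,\mathcal H^1(\Gamma).
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:regular}]
Let $\Gamma$ be the union of the bonds of $\gamma$, so that
$\mathcal H^1(\Gamma)\le n$. Fix a large power of two $L\ge8$ and a small
$\eta\le\delta/4$, both depending on $\delta$. The scale $K$ will be a power of
two with $K\ge K_0$ and $\eta K\ge2$. In this proof a \emph{cube} is a dyadic
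cube of side $LK$ meeting $\Gamma$. For large $n$ there are at most $Cn/(LK)$
cubes. Assign each visited box $Q$ to a cube containing a vertex of $\gamma$ in
$Q$. We sort the irregular boxes into four kinds and bound the number of each
kind by $\delta^dn/(4K)$. The first kind consists of the one or two boxes with a
loose end.

\step{1} Call a cube $P$ \emph{flat} if $\Gamma\cap3P$ lies within distance
$\eta K$ of a line $\ell_P$. By \eqref{eq:jones}, among any $N$ consecutive
dyadic values of $K$ there is one with at most $CLn/(N\eta^2K)$ non-flat cubes.
Each cube receives at most $(L+2)^d$ boxes. Taking $N$ large, we find $K\le K_1$
such that, for any grid, at most $\delta^dn/(4K)$ boxes are assigned to non-flat
cubes.

\step{2} Choose $s$ uniformly at random. The mean number of visits in (a) is at
most $Cn/K$. Consider the segments $\ell_P\cap3P$ for flat $P$. Their total
length is at most $Cn$, so the mean length of their parts within distance
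$2\eta K$ of the walls is at most $C\eta n$. Fix $s$ for which both quantities
are at most three times their means.

View $Q$ as the solid box bounded by walls. Let $Q^+$ and $Q^-$ be obtained by
moving its faces out and in by $2\eta K$. No point belongs to more than $2^d$ of
the sets $Q^+$. Call a box $Q$ assigned to a flat cube $P$ \emph{grazing} if
$\ell_P\cap(Q^+\setminus Q^-)$ has length more than $\delta K/2$. There are at
most $C\eta n/(\delta K)$ grazing boxes, which is small enough if $\eta$ is small.

\step{3} Let $Q$ be an irregular box of none of the previous kinds, assigned to
$P$. We call it a \emph{barrier}. Project $\Gamma\cap3P$ orthogonally on
$\ell_P$. Vertices of $\gamma$ in $Q$ project into $Q^+$. Points on bonds not
contained in $Q$ project outside $Q^-$. So the ends of the strands project into
$\ell_P\cap(Q^+\setminus Q^-)$, which consists of one or two intervals. Two ends
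projecting into the same interval are within distance
$\delta K/2+2\eta K\le\delta K$. Since $Q$ is irregular, there are two
intervals, separated by $\ell_P\cap Q^-$, and no strand has an end in each.

It follows that \emph{the projection of a sub-path of $\gamma$ contained in $3P$
cannot pass from one side of $\ell_P\cap Q^+$ to the other}. Indeed, such a
sub-path starts and ends outside $Q$. It consists of complete strands of $Q$ and
of portions using no bond of $Q$. Each of these begins and ends on the same side
of $\ell_P\cap Q^-$.

If $\gamma\subset3P$ for some cube $P$, then $\gamma$ visits at most $(3L+2)^d$
boxes and (b) is trivial for large $n$. Assume the contrary. Suppose that three
barriers assigned to $P$ have disjoint intervals $\ell_P\cap Q_i^+$, $i=1,2,3$,
in this order. Start from a vertex of $\gamma$ in $Q_2$ and follow $\gamma$,
forwards or backwards, until it is about to leave $3P$. The sets $Q_i^+$ are
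within $\ell^\infty$-distance $2K$ of $P$, and $L\ge8$. So the projection has
passed across $\ell_P\cap Q_1^+$ or $\ell_P\cap Q_3^+$, which is impossible.

A family of intervals without three disjoint members is pierced by two points.
Hence each cube receives at most $2^{d+1}$ barriers. In total there are at most
$Cn/(LK)$ of them, which is small enough if $L$ is large.
\end{proof}

\subsection{Skeletons and backbones}\label{ss:skel}
Fix $\delta$ and $K_0\ge1/\delta$, and select for each path of length $n$ a grid
as in Lemma~\ref{lem:regular}. The \emph{skeleton} $\sk$ of the path records this
grid, the end-point $D$, and all the steps crossing walls, together with their
times. We identify $\sk$ with the set of paths producing it, and write $w(\sk)$
for their total weight. The skeleton determines, in each visited box $Q$, the
pattern, the number $k_Q$ of strands, their lengths, and the number $m_Q$ of
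visits. We have $\sum_Qm_Q=n+1$ and $\sum_Qk_Q\le Cn/K$.

We choose trees $\cT_Q$ as a function of $\sk$.
\begin{itemize}
\item If $Q$ is regular, let $p,p'$ be the ports of a witness. Join each used
port to the nearer of $p,p'$ by a geodesic of $\Sigma$, and take a spanning tree
of each of the one or two components. Then $|\cT_Q|\le C\delta Kk_Q$. If there
are two odd trees we call $Q$ \emph{odd}, we use $p,p'$ as the ports $p_T$, and
we put $y_Q=u_{p'}-u_p$. Note that $\|y_Q\|_1\le m_Q$.
\item If $Q$ is irregular, take a $\delta K$-net of $\Sigma$ with at most
$C\delta^{1-d}$ points. Connect these points, join each used port to the nearest
one, and take a spanning tree. Then
$|\cT_Q|\le C\delta Kk_Q+C\delta^{1-d}K$.
\end{itemize}
These families are admissible; when there are two trees, the witness links them.
By Lemma~\ref{lem:regular},
\begin{equation}\label{eq:cost}
\sum_Q|\cT_Q|\le C\delta n .
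\end{equation}
The sewn path $\sigma_Q$ has length $m_Q+O(k_Q+|\cT_Q|)$. Its displacement is
$\pm y_Q+O(1)$ if $Q$ is odd. It is closed if $Q$ is not odd and has no loose
end. Given $\sk$, it determines the strands in $Q$. Therefore {\bf (E2)} and
Lemma~\ref{lem:sew} give
\begin{equation}\label{eq:product}
w(\sk)\le e^{C\delta n}\prod_Q\sum_{\sigma_Q}w(\sigma_Q),
\end{equation}
where each sum is over the paths which can result from the sewing in $Q$. These
all have the same length and the same end-points.

Next we define a graph on $\Z^d$. Its \emph{long edges} are the pairs
$\{u_p,u_{p'}\}$ of the odd boxes. Its \emph{short edges} are the following
bonds: those on which $\gamma$ crosses walls; the bonds $\{u_a,u_b\}$ for edges
$\{a,b\}$ of the trees with $u_a\ne u_b$; and those of a shortest lattice path
from each loose end to the tree of its box. For large $n$ there are at most
$C\delta n$ short edges.

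The points $0$ and $D$ are connected in this graph. To see this, count the ends
of strands in the component of $0$. Each box contributes an even number. The
attached ends are matched in pairs by the steps crossing walls, and so contribute
an even number too. Hence both loose ends are in this component.

Fix a self-avoiding path from $0$ to $D$ in the graph and call it the
\emph{backbone} of $\sk$. If it uses the long edge of $Q$, let $x_Q=\pm y_Q$ be
the corresponding increment. For all other boxes let $x_Q=0$.

\begin{proposition}\label{prop:skel}
Let $G\subset\R^d$ be finite and $\epsilon>0$. One can choose $\delta$ and $K_0$
so that, for large $n$, there are at most $e^{\epsilon n}$ skeletons, each has at
most $\epsilon n$ short edges, and
\begin{equation}\label{eq:master}
w(\sk)\le\exp\Bigl\{\epsilon n+\sum_Q\min_{g\in G}\bigl[\Lambda(g)m_Q-(g,x_Q)\bigr]\Bigr\}.
\end{equation}
In particular $\|D-\sum_Qx_Q\|_1\le\epsilon n$.
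\end{proposition}

\begin{proof}
There are at most $Cn/K$ crossing times, and each crossing uses one of the
$2dK^{d-1}$ ports of the current box. So the number of skeletons on a given grid
is at most $\exp\{Cn\log K/K+o(n)\}$. The number of grids is bounded.

By the definition of $\Lambda$, there is $C'=C'(\epsilon,G)$ such that the paths
of length $m$ and displacement $y$ have total weight at most
$C'\exp\{(\Lambda(g)+\epsilon/4)m-(g,y)\}$, for all $g\in G$. We use this in
\eqref{eq:product} when $x_Q\ne0$, reversing $\sigma_Q$ if necessary. When
$x_Q=0$ we use $Z_m\le C'e^{(\lambda_0+\epsilon/4)m}$ and
$\lambda_0\le\Lambda(g)$. By \eqref{eq:cost}, the accumulated error in the
exponent is at most $\epsilon n/2+C(G)\delta n+(Cn/K)\log C'$. Choose $\delta$
small and then $K_0$ large.
\end{proof}

\section{Irreducible decomposition of ballistic paths}
For $t\in\Z$ let $S_t=\{x:|x_1-t|\le r\}$. Consider a path started at $0$.
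\begin{itemize}
\item The level $t$ is \emph{$A$-tight} if $0\le t<D_1$ and the path makes at most
$A$ visits to $S_t$, all within distance $A$ of each other.
\item The level $t$ is a \emph{renewal level} if the visits to $S_t$ are $2r+1$
consecutive vertices, joined by steps $+\se_1$.
\end{itemize}
We first extract tight levels from the backbone, and then convert them into
renewal levels.

\subsection{Tight levels}
Given $a\in(0,1]$, call a box \emph{slow} if $(x_Q,\se_1)<am_Q$, and \emph{fast}
otherwise. Fast boxes lie on the backbone. The \emph{slow mass} of a skeleton is
the sum of $m_Q$ over its slow boxes.

\begin{lemma}\label{lem:tight}
For each $a\in(0,1]$ there is $\eta(a)>0$ with the following property. For every
$K_1$ there is $A$ such that, for large $n$, if a skeleton with $K\le K_1$ has at
most $\eta(a)n$ short edges and slow mass at most $\eta(a)n$, then each of its
paths has at least $an/4$ levels which are $A$-tight.
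\end{lemma}

\begin{proof}
Let $\eta\le a/6$. Run along the backbone, spending time $1$ on each short edge
and time $m_Q$ on the long edge of $Q$. This gives a $1$-Lipschitz curve $f$
with $f_1'\ge a$ outside a set $E$ of measure at most $2\eta n$. In particular
$D_1\ge a(1-\eta)n-2\eta n\ge an/2$.

At most $(2r+1)\eta n$ slabs $S_t$ are visited inside a slow box. If $A$ is large,
at most $\eta n$ slabs receive more than $A$ visits. Let $t\in[0,D_1)$ be any other
level which is not tight. Then $S_t$ contains points of two fast boxes at distance
more than $A$. Let $I=[s,s']$ be an interval of time such that $f(s)$ and $f(s')$
lie in these two boxes. Then $|I|\ge A-2dK_1$, while $f_1(s)$ and $f_1(s')$ are
within $K_1+r$ of $t$. For large $A$ we have $K_1+r\le a|I|/4$, and so
\[
a|I|-2|E\cap I|\le f_1(s')-f_1(s)\le a|I|/2 .
\]
Thus $|E\cap I|\ge a|I|/4$.

By Vitali's covering argument, there are disjoint intervals $I_1,I_2,\dots$ among
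these such that every $I$ meets some $I_i$ with $|I_i|\ge|I|$. We have
$\sum_i|I_i|\le8\eta n/a$. Each of the levels $t$ under consideration is within
$2|I_i|$ of the value of $f_1$ at the centre of some $I_i$. So there are at most
$40\eta n/a$ of them. It suffices to take $(2r+2)\eta+40\eta/a\le a/4$.
\end{proof}

\subsection{Renewal levels}
Write $W_h(\gamma)=w(\gamma)e^{(h,D(\gamma))-\Lambda(h)|\gamma|}$. The paths of
length at most $2n$ have total $W_h$-weight at most $e^{o(n)}$. The next lemma is
a counting argument of the kind used in Kesten's pattern theorem \cite{K}.

\begin{lemma}\label{lem:renew}
For all $h\in\R^d$ and $A,\alpha>0$ there is $\delta>0$ such that, for large $n$,
the set $\mathcal A_n$ of paths of length $n$ with at least $\alpha n$ $A$-tight
levels and at most $\delta n$ renewal levels satisfies
$W_h(\mathcal A_n)\le e^{-\delta n/2}$.
\end{lemma}

\begin{proof}
Here constants may depend on $h$, $A$ and $\alpha$, but not on $\delta$. For each
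$\gamma\in\mathcal A_n$ fix $N=\lfloor cn\rfloor$ tight levels at mutual distances
at least $4r$. Let $j=\lceil\delta n\rceil$, and choose any $j$ of these levels,
$t_1<\dots<t_j$. Cut $\gamma$ along the hyperplanes $\{x_1=t_i+\frac12\}$.

Enclose each of the $j+1$ portions in a rectangular box with faces on the adjacent
cuts. By tightness, the used ports of such a face are covered by a tree of size
at most $C$ in that face. This tree is odd, since $0\le t_i<D_1$. A middle portion
has two odd trees, and so some strand links them. The first and the last portion
have one odd tree and one loose end. Thus Lemma~\ref{lem:sew} applies and gives
paths $\sigma_0,\dots,\sigma_j$. Oriented from left to right, each $\sigma_i$ with
$i<j$ ends in its rightmost hyperplane, and each $\sigma_i$ with $i>0$ starts in
its leftmost one. Concatenate their translates, inserting $2r+2$ steps $+\se_1$
between consecutive ones. Call the result $\gamma'$.

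By tightness, {\bf (E1)} and {\bf (E2)}, the length and the displacement change by
at most $Cj$, and $\Phi(\gamma')\le\Phi(\gamma)+Cj$. Hence
$W_h(\gamma')\ge e^{-Cj}W_h(\gamma)$.

We claim that at most $e^{Cj}$ choices of $(\gamma,t_1,\dots,t_j)$ lead to a given
$\gamma'$. The middle of each inserted segment is a renewal level of $\gamma'$.
Any renewal level of $\gamma'$ at distance more than $C$ from these segments
comes from a slab which $\gamma$ visits in one straight run. That run has
direction $+\se_1$ because $D_1(\gamma)>0$, so the level was a renewal level of
$\gamma$. Consequently $\gamma'$ has at most $\delta n+Cj\le Cj$ renewal levels,
and there are at most $2^{Cj}$ ways to locate the inserted segments.

Once they are located, we know the $\sigma_i$. We therefore know, up to
translation and reversal, the maximal sub-paths of $\gamma$ avoiding the
hyperplanes $\{x_1=t_i\}$ and $\{x_1=t_i+1\}$. To rebuild $\gamma$, it suffices to
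specify at each cut the relative translation of the two sides, the visits to these
two hyperplanes, and the way these visits are linked to each other and to the
adjacent sub-paths. By tightness there are at most $C$ possibilities per cut. This
proves the claim.

For small $\delta$ we have $|\gamma'|\le2n$, and so
$\binom NjW_h(\mathcal A_n)\le e^{Cj+o(n)}$. Also
$\binom Nj\ge(N/j)^j\ge e^{(C+1)j}$ if $\delta$ is small enough.
\end{proof}

\subsection{Irreducible pieces and the mass gap}
To \emph{prolong} a path at an end is to add there $r$ steps $+\se_1$. We
consider three families of paths, up to translation.
\begin{itemize}
\item $\Omega$ consists of the paths which, prolonged at both ends, have exactly
two renewal levels, those of the two original end-points.
\item $\Omega_\rL$ consists of the paths which, prolonged at the final end, have
the level of that end as their only renewal level.
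\item $\Omega_\rR$ is defined likewise, with the initial end.
\end{itemize}
Cutting at all renewal levels is a bijection from paths having a renewal level
onto sequences
\[
(\omega_\rL,\omega_1,\dots,\omega_j,\omega_\rR)\in
\Omega_\rL\times\Omega^j\times\Omega_\rR,\qquad j\ge0 .
\]
Write $\Phi=\sum_xE_x$, sharing each bond term equally between its two sites. For
$\omega\in\Omega$ running from level $t$ to level $t'$, let
$\hat\Phi(\omega)=\sum_{t<x_1\le t'}E_x$, computed in the prolonged path. On
$\Omega_\rL$ and $\Omega_\rR$ use the corresponding half-spaces. As $r>\rho$, the
energy of a path is exactly the sum of the values of $\hat\Phi$ over its pieces.

Put $F(g,z)=\sum_{\omega\in\Omega}e^{-\hat\Phi(\omega)+(g,D(\omega))}z^{|\omega|}$.
Define $F_\rL$ and $F_\rR$ in the same way, and let $F_0$ be the generating function
of the paths without renewal levels. Then
\begin{equation}\label{eq:renewal}
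\sum_nZ_n^gz^n=F_0(g,z)+\frac{F_\rL(g,z)F_\rR(g,z)}{1-F(g,z)} .
\end{equation}

\begin{theorem}[Mass gap]\label{thm:gap}
Let $h_1>0$ and $h'=h-h_1\se_1$, and suppose that $\Lambda(h')<\Lambda(h)$. Then
there is $\delta>0$ such that, for large $n$, the paths of length $n$ with at most
$\delta n$ renewal levels have total $W_h$-weight at most $e^{-\delta n}$.
Consequently there is $\nu>0$ such that $F,F_\rL,F_\rR,F_0$ converge absolutely for
$\|\operatorname{Re}g-h\|\le\nu$ and $|z|\le e^{-\Lambda(h)+\nu}$.
\end{theorem}

\begin{proof}
Let $\Delta=\Lambda(h)-\Lambda(h')$, $a=\min\{1,\Delta/(2h_1)\}$ and $\eta=\eta(a)$.
Apply Proposition~\ref{prop:skel} with $G=\{h,h'\}$ and $\epsilon\le\eta$. For a
slow box,
\[
\Lambda(h')m_Q-(h',x_Q)\le\Lambda(h)m_Q-(h,x_Q)-\tfrac12\Delta m_Q .
\]
So the skeletons with slow mass above $\eta n$ have total $W_h$-weight at most
$C(h)\exp\{(2+\|h\|)\epsilon n-\Delta\eta n/2\}$. This is exponentially small if
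$\epsilon$ is small. To the paths of all other skeletons apply
Lemmas~\ref{lem:tight} and~\ref{lem:renew}. This proves the first assertion.

A prolonged piece has at most two renewal levels, and its energy differs from
$\hat\Phi$ by at most $C$. Since $\|D(\omega)\|\le|\omega|$, the second assertion
follows.
\end{proof}

\section{Proof of the main result}
\subsection{Local limit theorem in the ballistic phase}\label{ss:llt}
Suppose first that $h$ satisfies the hypotheses of Theorem~\ref{thm:gap}. For real
$g$ near $h$, the left side of \eqref{eq:renewal} has radius of convergence
$e^{-\Lambda(g)}$, whereas the four series on the right converge in a larger disc.
Hence
\[
F(g,e^{-\Lambda(g)})=1 .
\]
The terms of this sum define a probability measure $\mathbb Q_g$ on $\Omega$ with
exponential tails. By the implicit function theorem, $\Lambda$ extends analytically
to a complex neighbourhood of $h$. Differentiating, we find
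\[
\nabla\Lambda(g)=\frac{\E_gD}{\E_g|\omega|},\qquad
\nabla^2\Lambda(g)=\frac{\operatorname{Cov}_g\bigl(D-|\omega|\nabla\Lambda(g)\bigr)}{\E_g|\omega|},
\]
with moments taken under $\mathbb Q_g$.

The single step $\se_1$ belongs to $\Omega$. For $i\ge2$, the path made of $r+1$
steps $\se_1$, one step $\pm\se_i$ and $r+1$ steps $\se_1$ is a concatenation of
elements of $\Omega$. So the group generated by the vectors $(D(\omega),|\omega|)$,
for $\omega$ in the support of $\mathbb Q_g$, contains $(\se_1,1)$ and
$(\pm\se_i,1)$ for $i\ge2$. These vectors span $\R^{d+1}$, and so the Hessian is
positive definite.

We now remove the extra hypotheses, by induction on the number of non-zero
coordinates of $h\notin\K$. By symmetry we may assume $h_1>0$. The function
$t\mapsto\Lambda(h'+t\se_1)$ is convex and even. If $\Lambda(h')\ge\Lambda(h)$, it is
therefore constant on $[0,h_1]$, and $h'\notin\K$. But then the induction
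hypothesis says that $\Lambda$ is strictly convex near $h'$, a contradiction. Thus
\emph{Theorem~\ref{thm:gap} applies to every $h\notin\K$ with $h_1>0$}, and
$\Lambda$ is analytic with positive definite Hessian on $\R^d\setminus\K$. By
convexity $\nabla\Lambda$ is injective there, and
$(h,\nabla\Lambda(h))\ge\Lambda(h)-\lambda_0>0$.

Let $\theta$ belong to the torus $(\R/2\pi\Z)^d$. If $F(g+i\theta,z)=1$ with
$|z|\le e^{-\Lambda(g)}$, then $z=\zeta e^{-\Lambda(g)}$ with $|\zeta|=1$, and
$\zeta^{|\omega|}e^{i(\theta,D(\omega))}=1$ on the support of $\mathbb Q_g$. In view
of the generators found above, $(\theta,\zeta)$ is $(0,1)$ or $(\bar\pi,-1)$, where
$\bar\pi=(\pi,\dots,\pi)$. Apply the residue theorem to \eqref{eq:renewal}. By
compactness there are $\theta_0,c'>0$ such that, uniformly over real $g$ near $h$,
\begin{equation}\label{eq:residue}
Z_n^{g+i\theta}=B(g+i\theta)e^{n\Lambda(g+i\theta)}+O(e^{(\Lambda(g)-c')n})
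\qquad(\|\theta\|\le\theta_0),
\end{equation}
and $Z_n^{g+i\theta}=O(e^{(\Lambda(g)-c')n})$ when $\theta$ is at distance at least
$\theta_0$ from $0$ and $\bar\pi$. Here $B=F_\rL F_\rR/(z\partial_zF)$, evaluated at
$z=e^{-\Lambda}$. It is analytic, and positive at real points.

Taking $\theta=0$ gives the asymptotics of $Z_n^g$. Then \eqref{eq:ball} follows
from the exponential Chebyshev inequality. Finally, for any $h,g\notin\K$,
\[
\PP_n^h(D=x)=\frac{e^{(h-g,x)}}{(2\pi)^dZ_n^h}\int Z_n^{g+i\theta}e^{-i(\theta,x)}\,d\theta .
\]
Choose $g$ with $\nabla\Lambda(g)=x/n$. If $\|x\|_1\equiv n\pmod2$, the integrand is
invariant under $\theta\mapsto\theta+\bar\pi$. By \eqref{eq:residue} and Laplace's
method, the integral equals
\[
2B(g)e^{n\Lambda(g)}(2\pi/n)^{d/2}\bigl(\det\nabla^2\Lambda(g)\bigr)^{-1/2}(1+o(1)),
\]
locally uniformly in $g$. Since $J_h(x/n)=(g-h,x/n)-\Lambda(g)+\Lambda(h)$, this is
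\eqref{eq:llt}. Part 2) is proved.

\subsection{Zero drift}
The proof of the next lemma is a variant of the stick-breaking argument of
\cite{DH}.

\begin{lemma}\label{lem:few}
For every $\delta>0$ there is $c'>0$ such that, for large $n$, the paths of length
$n$ with at least $\delta n$ renewal levels have total weight at most
$e^{(\lambda_0-c')n}$.
\end{lemma}

\begin{proof}
Let $\mathbb Q(\omega)=e^{-\hat\Phi(\omega)-\lambda_0|\omega|}$ and
$f(s)=F(0,e^{-\lambda_0-s})$. For $s>0$ the series \eqref{eq:renewal} converges at
$(0,e^{-\lambda_0-s})$. So $F_\rL$ and $F_\rR$ are finite there, and $f(s)<1$. In
particular $\mathbb Q(\Omega)\le1$. The weight to be estimated is at most
$C(s)e^{(\lambda_0+s)n}f(s)^{\delta n}$. If $\mathbb Q(\Omega)<1$, or if
$\sum_\omega|\omega|\mathbb Q(\omega)=\infty$, then $(1-f(s))/s\to\infty$ as
$s\downarrow0$, and a small $s$ gives the result.

It remains to exclude that $\mathbb Q$ is a probability measure with finite mean
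length. Suppose that it is. By symmetry the mean displacement is $\mu\se_1$, with
$\mu\ge1$. Let $Y_i=\{x:\sum_{k\ne i}|x_k|\le x_i/20\}$. Take independent pieces
$\omega_1,\dots,\omega_j$ of law $\mathbb Q$, concatenate them, and add $b$ steps
$\se_1$ at both ends. Call the result $\alpha$. By the strong law of large numbers,
applied from each of the two ends, we can fix $b\ge r$ so that for all large $j$,
with probability at least $1/2$,
\[
\alpha\subset Y_1\cap(D(\alpha)-Y_1),\qquad
\mu j/2\le D_1(\alpha)\le3\mu j/2,\qquad|\alpha|\le Cj .
\]
Let $\mathcal D_1$ be the set of all such paths with $J\le j\le2J$. Different
sequences of pieces give different paths, and so
$\sum_{\alpha\in\mathcal D_1}W_0(\alpha)\ge cJ$, with $c$ independent of $J$. Let
$\mathcal D_2$ be the image of $\mathcal D_1$ under the exchange of the first two
coordinates.

Concatenate $\alpha_1,\dots,\alpha_{2k}$, taken alternately from $\mathcal D_1$ and
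$\mathcal D_2$. The factors are separated by hyperplanes
$\{x_1+x_2=\text{const}\}$. Because of the cones, they interact only within a
bounded distance of the junctions. So the energy is at most
$\sum_i\Phi(\alpha_i)+Ck$.

The concatenation determines its factors. Indeed, suppose that it has another
decomposition whose first factor $\alpha_1'$ is longer than $\alpha_1$. If
$\alpha_1'$ ends within $\alpha_2$, then $D(\alpha_1')-D(\alpha_1)$ is a non-zero
element of $Y_1\cap Y_2=\{0\}$. Otherwise $y=D(\alpha_1)+D(\alpha_2)$ lies on
$\alpha_1'$, hence in $Y_1$. But with $R=\mu J/2$ we have $y_2\ge0.7R$ and
$y_1\le6.3R$, so $y\notin Y_1$. The later factors are treated in the same way.

We conclude that $\sum_{n\le CJk}Z_ne^{-\lambda_0n}\ge(cJ)^{2k}$ for all $k$. For
large $J$ this contradicts the definition of $\lambda_0$.
\end{proof}

\begin{proposition}\label{prop:zero}
$\Lambda(g)=\lambda_0+o(\|g\|)$ as $g\to0$.
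\end{proposition}

\begin{proof}
Let $v\in[0,1]$ be the right derivative of $t\mapsto\Lambda(t\se_1)$ at $0$. By
convexity and symmetry it suffices to show that $v=0$. Suppose that $v>0$. The idea
is that no box can move faster than $v$, so that a path of speed close to $v$ has
little slow mass.

Take $a=v/2$, $\eta=\eta(a)$ and $\tau=v\eta/16$. Fix $t>0$ with
$\Lambda(t\se_1)\le\lambda_0+t(v+\tau)$. Apply Proposition~\ref{prop:skel} with
$G=\{0,t\se_1\}$ and $\epsilon=\min\{\tau,t\tau/4\}$. It gives
\[
w(\sk)\le e^{\epsilon n+\lambda_0(n+1)-tX(\sk)},\qquad
X(\sk)=\sum_Q\bigl((x_Q,\se_1)-(v+\tau)m_Q\bigr)_+ .
\]
So the skeletons with $X>\tau n$ have total weight at most
$Ce^{(\lambda_0-t\tau/2)n}$. If $X\le\tau n$ and $D_1\ge(v-\tau)n$, then the slow
mass $m$ satisfies
\[
(v-2\tau)n\le\sum_Q(x_Q,\se_1)\le(v+\tau)(n+1)+\tau n-vm/2 .
\]
Hence $m\le\eta n$ for large $n$, and Lemma~\ref{lem:tight} applies. Among the paths
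of these skeletons, those with few renewal levels are controlled by
Lemma~\ref{lem:renew} with $h=0$, and the others by Lemma~\ref{lem:few}.

Altogether, the paths with $D_1\ge(v-\tau)n$ have total weight at most
$e^{(\lambda_0-c')n}$ for some $c'>0$. For small $s>0$ this gives
\[
\Lambda(s\se_1)\le\max\{\lambda_0+s(v-\tau),\ \lambda_0-c'+s\}<\lambda_0+sv,
\]
which contradicts convexity.
\end{proof}

\subsection{Existence of the free energy}
By Lemma~\ref{lem:closed} in the Appendix,
$\lambda^\circ=\lim\frac1{2n}\log Z_{2n}^\circ$ exists and
$\lambda^\circ\le\liminf\frac1n\log Z_n$. We prove that $\lambda_0\le\lambda^\circ$.

Fix $\eta,\epsilon>0$. By Proposition~\ref{prop:zero} there is $t>0$ with
$\Lambda(t\se_1)\le\lambda_0+t\eta/2$. We estimate the factors in \eqref{eq:product}
again, without using the backbone. As in Proposition~\ref{prop:skel}, the errors add
up to at most $\epsilon n$ if $\delta$ is small and $K_0$ is large. Up to these
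errors the factors are bounded as follows.
\begin{itemize}
\item If $Q$ is not odd and has no loose end, then $\sigma_Q$ is closed. The factor
is at most $e^{\lambda^\circ m_Q}$.
\item If $Q$ is odd and $\|y_Q\|_\infty\le\eta m_Q$, we first merge its two trees
into one, using a geodesic of $\Sigma$ from $p$ to $p'$. This adds at most
$C\eta m_Q+C$ vertices, and the sewn path becomes closed. The factor is at most
$e^{(\lambda^\circ+C\eta)m_Q}$.
\item If $Q$ is odd and $\|y_Q\|_\infty>\eta m_Q$, we tilt by a suitable
$g\in\{\pm t\se_i\}$. The factor is at most
$e^{(\Lambda(t\se_1)-t\eta)m_Q}\le e^{(\lambda_0-t\eta/2)m_Q}$.
\item If $Q$ has a loose end, then $\sigma_Q$ stays in a cube of side $K_1+2M$. By
Lemma~\ref{lem:confined} the factor is at most $e^{\lambda^\circ m_Q+o(n)}$. There
are at most two such boxes.
\end{itemize}
Summing over skeletons,
\[
\lambda_0\le\max\{\lambda^\circ+C\eta,\ \lambda_0-t\eta/2\}+2\epsilon .
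\]
Let $\epsilon\to0$ and then $\eta\to0$. We obtain $\lambda_0=\lambda^\circ$ and
$\frac1n\log Z_n\to\lambda_0$. Since $Z_n^h\ge Z_n$, the limit defining $\Lambda(h)$
exists for $h\in\K$. For $h\notin\K$ it exists by Section~\ref{ss:llt}.

\subsection{Large deviations and the sub-ballistic phase}
Since $\Lambda$ is a finite limit, the large deviation upper bound with rate $J_h$
follows from the exponential Chebyshev inequality. If $h\in\operatorname{int}\K$,
restricting the supremum in $J_h$ to $g\in\K$ gives
$J_h(u)\ge\operatorname{dist}(h,\partial\K)\|u\|$. By Proposition~\ref{prop:zero},
$J_0$ vanishes only at $0$. This proves part 3).

By convexity, it suffices to prove the lower bound near points $u$ interior to the
domain of $J_h$. Such a point is a subgradient of $\Lambda$ at some $g$. If
$\Lambda$ is differentiable at $g$, then $D/n\to u$ in $\PP_n^g$-probability, and
the usual change of measure applies. Otherwise $g\in\partial\K\setminus\{0\}$, and
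we may assume $g_1>0$. We must show that the paths with $D/n$ near $u$ have total
weight about $e^{n(\lambda_0-(g,u))}$ or more.

The subdifferential of a finite convex function is the convex hull of the limits of
its gradients \cite[Theorem~25.6]{R}, and on $\K$ the gradient vanishes wherever it
exists. So $u$ can be approximated by finite sums $\sum_is_iv_i$, where $s_i>0$,
$\sum_is_i<1$ and $v_i=\nabla\Lambda(g^i)$ with $g^i\notin\K$ arbitrarily close to
$g$. By the law of large numbers under $\mathbb Q_{g^i}$, the concatenations of
elements of $\Omega$ with length $s_in+o(n)$ and displacement $s_inv_i+o(n)$ have
total weight at least $\exp\{s_in(\Lambda(g^i)-(g^i,v_i))+o(n)\}$. Place such paths
one after another. Use the remaining time for a straight segment of bounded length,
followed by a closed path opened at its left handle (see the Appendix). The closed
paths contribute $\exp\{(1-\sum_is_i)\lambda_0n+o(n)\}$. The junctions cost a bounded
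energy and can be located in polynomially many ways. Letting $g^i\to g$ gives the
required bound. Theorem~\ref{thm:main} is proved.\qed

\appendix
\section{Closed paths}
The first lemma adapts the classical concatenation of polygons, compare \cite{TJOW}.

\begin{lemma}\label{lem:closed}
The limit $\lambda^\circ=\lim\frac1{2n}\log Z^\circ_{2n}$ exists and is finite, and
$\liminf\frac1n\log Z_n\ge\lambda^\circ$.
\end{lemma}

\begin{proof}
The upper limit is finite, and rectangles show that it is not $-\infty$. A \emph{left
handle} of a closed path is a step parallel to $\se_2$ in the leftmost hyperplane
$\{x_1=\text{const}\}$ that it visits. Right handles are defined likewise. We first
give a closed path of length $m\ge4$ a left handle, lying strictly to the left of the
original path.

If the leftmost hyperplane contains a step from $u$ to $u'$, replace it by
$u,u-\se_1,\dots,u'-\se_1,u'$. Here the dots stand for a self-avoiding path of at most
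three steps in the new hyperplane, one of which is parallel to $\se_2$.

Otherwise, every visit to a leftmost site $u$ has the form $u+\se_1,u,u+\se_1$. In
this case $\phi(2)$ and $\chi(2)$ are finite. If $u$ is visited more than once, delete
one of these visits. At a remaining visit insert the loop
\[
u,\ u-\se_1,\ u-2\se_1,\ u-2\se_1+\se_2,\ u-\se_1+\se_2,\ u-\se_1,\ u .
\]
The local time at $u$ is then unchanged or equal to $2$. Proceed in the same way on the
right. The length changes by at most $C$, the energy increases by at most $C$ by
{\bf (E1)}, and the operation is at most $m^C$-to-one.

Let $N$ be large and even, and let $k=\lfloor N/(m+C_1)\rfloor$ with $C_1$ a large
constant. Take $k$ modified paths. Place them from left to right so that each right
handle faces the next left handle at distance $r$. Replace each pair of facing handles
by two parallel segments, and lengthen the last pair of segments so that the total
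length is $N$. The result is a closed path. Its energy exceeds the sum of the $k$
original energies by at most $C(k+m)$, and it determines the original paths up to
$m^{Ck}$ choices. Hence
\[
Z_N^\circ\ge e^{-Cm}\bigl(m^{-C}Z_m^\circ\bigr)^k .
\]
Let $N\to\infty$, and then let $m\to\infty$ along a sequence achieving the upper limit.
This proves convergence. Deleting the last one or two steps of a closed path gives
$Z_{N-1},Z_{N-2}\ge cZ_N^\circ$.
\end{proof}

\begin{lemma}\label{lem:confined}
Let $V\subset\Z^d$ be finite. The paths of length $m$ contained in $V$ have total
weight at most $e^{\lambda^\circ m+o(m)}$.
\end{lemma}

\begin{proof}
Here constants may depend on $V$. Cut the path at its last visit to its starting point,
take one step, and repeat. This decomposes it into at most $|V|$ closed paths,
separated by single steps. Discard these steps and the closed paths of length zero. As
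long as two of the closed paths share a site, splice them there into one.

We end with at most $|V|$ closed paths on disjoint sets of sites, of total length
between $m-|V|$ and $m$. Their local times do not exceed those of the original path,
and the terms involving $\psi$ are bounded by $C$. So their energies add up to at most
the original energy plus $C$. The construction is at most $(m+1)^C$-to-one. Finally,
for every $\epsilon>0$ we have $Z_j^\circ\le C(\epsilon)e^{(\lambda^\circ+\epsilon)j}$
for all $j$.
\end{proof}

\end{document}
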